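\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{introThm}{Theorem}
\renewcommand{\theintroThm}{\Alph{introThm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coker}{coker}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bR}{\mathbb R}
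\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}

\begin{document}

\title{Minimal log discrepancies of threefolds in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the minimal log discrepancy of a three-dimensional pair over an algebraically closed field of any characteristic is lower semicontinuous, and hence at most $3$. This proves Ambro's conjecture and Shokurov's upper bound for threefolds in positive characteristic, including characteristics $2$, $3$ and $5$. We also show that canonical and terminal threefold singularities are preserved by $\bQ$-Gorenstein deformations, in equal and in mixed characteristic.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of any characteristic. Let $(X,\Delta)$ be a pair over $k$, that is, a normal variety with an effective $\bR$-divisor such that $K_X+\Delta$ is $\bR$-Cartier. For a closed point $x$, let $\mld_x(X,\Delta)$ be the infimum of the log discrepancies of the divisors with centre $x$.

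Shokurov \cite{Sho88} conjectured that $\mld_x(X,\Delta)\le\dim X$. Ambro \cite{Amb99} conjectured, more strongly, that this number is lower semicontinuous in $x$. Both statements are now known in characteristic zero. In this paper we prove them for threefolds in every characteristic, and we show that canonical and terminal threefold singularities survive deformation. The proofs use resolution of threefold singularities and a count of parameters for curves. They use no classification, no vanishing theorem of Kodaira type and no minimal model program. The results are as follows.

\subsection*{Semicontinuity}
For threefolds in characteristic zero, the upper bound rests on the Reid--Mori classification of terminal singularities, through the work of Kawamata \cite{Kaw93} and Markushevich \cite{Mar96}. Ambro \cite{Amb99} deduced semicontinuity from this. Ein, Musta\c t\u a and Yasuda treated local complete intersections by means of arcs \cite{EMY03,EM04}. Very recently Landi \cite{Lan26} proved both conjectures in all dimensions in characteristic zero.

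In positive characteristic the classification breaks down. Terminal threefolds need not be Cohen--Macaulay in characteristics $2$, $3$ and $5$ \cite{Tot24}, and Reid's description of canonical singularities has exceptions \cite{Hir16}. To our knowledge, both conjectures were open for threefolds in every positive characteristic.

\begin{introThm}[see Theorem \ref{thm:lsc}]\label{thm:A}
Let $(X,\Delta)$ be a three-dimensional pair over $k$. The function $x\mapsto\mld_x(X,\Delta)$ on closed points is lower semicontinuous. In particular, it is at most $3$.
\end{introThm}

Shokurov also predicted that $\mld_x(X,\Delta)>2$ forces a threefold to be smooth at $x$. We do not prove this refinement.

\subsection*{Deformations}
In characteristic zero, small deformations of canonical and of terminal singularities are again of the same kind, by Kawamata \cite{Kaw99} and Nakayama \cite{Nak04}. Bernasconi, Brivio and Filipazzi \cite{BBF23} proved an analogue for threefolds in positive and mixed characteristic. Their result requires residue characteristic $p>5$ and is conditional on log resolution of fourfolds. For $\bQ$-Gorenstein families we remove both restrictions.

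\begin{introThm}[see Theorem \ref{thm:def}]\label{thm:B}
Let $R$ be a complete discrete valuation ring with residue field $k$. Let $(\cX,\Delta)$ be a flat family of three-dimensional pairs over $R$ with $K_{\cX/R}+\Delta$ $\bR$-Cartier. If the special fibre is canonical (resp.\ terminal), then the geometric generic fibre is canonical (resp.\ terminal) at every point which specializes to the special fibre.
\end{introThm}

Thus a threefold singularity in characteristic zero is canonical or terminal as soon as a $\bQ$-Gorenstein model of it has this property modulo a single prime, which may be $2$, $3$ or $5$. For log terminal and log canonical singularities, criteria of this kind in terms of Frobenius are given in \cite{ST21}.

\medskip\noindent\textbf{Outline of the proofs.}
Both theorems follow from one inequality, Theorem \ref{thm:main}. Consider a germ of a relative curve in $\cX$ at a point $x$ of the special fibre. Its generic fibre meets the discrepancy divisor of a smooth model with some total multiplicity $\kappa$. We show that $\kappa\ge\mld_x-1$, provided that $\mld_x\ge1$.

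To see this, we place the germ in a scheme of finite type over $R$ which parametrizes curves in a rational threefold, together with formal lifts to $\cX$ at finitely many points. Deformation theory gives a lower bound, in terms of $\kappa$, for the dimension of a component $M$ of this scheme. The special fibre of $M$ has the same dimension as its generic fibre. An induction reduces us to the case where a general curve in the special fibre has nontrivial local conditions only at $x$. Deformation theory then gives an upper bound for that dimension, in terms of $\mld_x$. The genus may drop under specialization. This does no harm, because the expected dimension of a space of curves in a \emph{threefold} does not depend on the genus.

Several ingredients are borrowed. Reading log discrepancies as codimensions in spaces of arcs is the method of \cite{EMY03}. Keeping track of all the points at which a nearby curve returns to the singularity is an idea from the solution of the Nash problem \cite{FP12}. Our parameter scheme is a variant of Drinfeld's finite-dimensional model of an arc space \cite{Dri02}. Non-separated algebraic spaces were used to deform curves on singular varieties by Koll\'ar \cite{Kol92}.

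\section{Notation and preliminaries}

An \emph{arc} on a scheme is a morphism $\gamma$ from $\Spec\Omega[\![u]\!]$, where $\Omega$ is an algebraically closed field. If $H$ is an $\bR$-Cartier divisor whose support does not contain $\gamma$, then $\ord_\gamma H$ is the multiplicity of $\gamma^*H$. A \emph{trait} is a complete discrete valuation ring with algebraically closed residue field. Extensions of traits are local and injective.

\subsection{Log discrepancies}
We write $a(E)$ for the log discrepancy of a prime divisor $E$ over a pair. The pair is \emph{canonical} (resp.\ \emph{terminal}) if $a(E)\ge1$ (resp.\ $a(E)>1$) for all exceptional $E$. For the generic point $\eta$ of a curve, $\mld_\eta$ is the infimum of $a(E)$ over the divisors whose centre is that curve.

We use resolution in the following form \cite{CP08,CP19,Cut09}. Let $X$ be a threefold over $k$ and $J$ a nonzero ideal sheaf whose zero set contains the singular locus. Then there is a proper birational $Y\to X$, which is an isomorphism outside $V(J)$, such that $Y$ is smooth and $J\cO_Y$ defines a divisor with simple normal crossing support. The usual consequences hold in every characteristic; compare \cite[\S2]{Amb99}.

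\begin{lm}\label{lm:mld}
Let $(X,\Delta)$ be a three-dimensional pair over $k$.
\begin{itemize}
\item[(i)] The function $x\mapsto\mld_x$ is constructible and takes finitely many values. It equals $-\infty$ exactly on the closed set where the pair is not log canonical.
\item[(ii)] If $\Gamma$ is an irreducible curve with generic point $\eta$, then $\mld_x=\mld_\eta+1$ for general $x\in\Gamma$.
\item[(iii)] Let $Y$ be a log resolution with boundary $\sum H_i$ on which the fibre over $x$ is a union of some of the $H_i$. If $\mld_x\ge0$, then $\sum_i a(H_i)\ord_\gamma H_i\ge\mld_x$ for each arc $\gamma$ on $Y$ centred over $x$ and not contained in $\bigcup H_i$.
\end{itemize}
These invariants do not change under algebraically closed extensions of $k$.
\end{lm}
\begin{proof}
Let $\xi$ be a point of a log resolution with $a(H_i)\ge0$ for all $H_i\ni\xi$. The least log discrepancy of a divisor centred at $\xi$ is $\operatorname{codim}\xi-\sum_{H_i\ni\xi}(1-a(H_i))$; see \cite[\S2.1]{Kol13}. If $a(H_i)<0$, then repeated blowups give $\mld_x=-\infty$ on the image of $H_i$. This proves (iii) and the last assertion. It also proves (i), since the fibre dimensions of the strata over $X$ are constructible. For (ii), arrange that the preimage of $\Gamma$ is a union of some $H_i$. Every stratum which meets the fibre over a general $x\in\Gamma$ dominates $\Gamma$, so it meets this fibre in codimension one.
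\end{proof}

We also need a fact about a regular two-dimensional local scheme with an effective boundary of multiplicity $\lambda<1$ at the closed point:
\begin{equation}\label{eq:surface}
\text{the minimal log discrepancy at the closed point is }2-\lambda.
\end{equation}
Indeed, the first blowup gives this value. Its exceptional curve has negative coefficient, and the strict transform of the boundary has multiplicity at most $\lambda$ everywhere. So induction on the number of blowups applies.

\subsection{Families and coordinates}
Let $R$ be a trait with uniformizer $\varpi$, residue field $k$ and fraction field $K$. A \emph{family} $(\cX,\Delta)$ consists of a flat separated $R$-scheme of finite type whose geometric fibres are normal threefolds, and an effective $\bR$-divisor $\Delta$ containing no fibre, such that $K_{\cX/R}+\Delta$ is $\bR$-Cartier. Its fibres are pairs $(X_k,\Delta_k)$ and $(X_{\bar K},\Delta_{\bar K})$. This notion is stable under extension of traits. We make finite extensions of $R$ freely, so that given objects over $\bar K$ are defined over $K$.

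Fix a closed point $x\in X_k$ and a section $\sigma\in\cX(R)$ through $x$. We also write $\sigma$ for the corresponding point of $X_K$.

\begin{lm}\label{lm:coord}
Let $W\subset X_K$ be closed and nowhere dense. After replacing $\cX$ by an affine neighbourhood of $x$, there are functions $t,z,w,y$ on $\cX$ and a polynomial relation $F(t,z,w,y)=0$ over $R$, monic in $y$, with the following properties.
\begin{itemize}
\item[(i)] The functions $t,z,w$ vanish on $\sigma$, and $\cX$ is open in the normalization $\overline\cX$ of the hypersurface $\{F=0\}$.
\item[(ii)] The function $b=(\partial F/\partial y)(t,z,w,y)$ is nonzero on $X_k$, and it vanishes on $\sigma$, on $W$ and on $\Supp\Delta$.
\end{itemize}
\end{lm}
\begin{proof}
Choose $t,z,w$ vanishing on $\sigma$ whose restrictions to $X_k$ are a system of parameters at $x$ and a separating transcendence basis. Replacing $w$ by $w+w^2$, we may assume that the map to $\bA^3_R$ has degree $n\ge2$. It is quasi-finite near $x$ and \'etale at the generic point of $X_k$. By Zariski's main theorem, a neighbourhood of $x$ is open in the normalization of $\bA^3_R$ in the function field. Choose an integral primitive element $y$ for which $b$ is a unit at the generic point of $X_k$. Finally, choose $h\in R[t,z,w]$, not divisible by $\varpi$, which vanishes on the images of $\sigma$, $W$ and $\Supp\Delta$. Replacing $y$ by $hy$ multiplies $b$ by $h^{n-1}$.
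\end{proof}

Where $b\ne0$, the scheme $\cX$ is open in the hypersurface and \'etale over $\bA^3_R$. Put
\[
\omega=dt\wedge dz\wedge dw,\qquad D=\dv(\omega)+\Delta.
\]
The divisor $D$ is $\bR$-Cartier and supported on $\{b=0\}$. For a divisor $E$ over either geometric fibre,
\begin{equation}\label{eq:a}
a(E)=1+\ord_E\omega-\ord_E D.
\end{equation}
Locally, $D$ is a real combination of divisors of functions which divide a power of $b$. To see this, write $D$ as a combination of principal divisors with coefficients linearly independent over $\bQ$.

\subsection{Deformations of curves}
The next lemma lets us treat a curve with formal lifts as a single morphism.

\begin{lm}\label{lm:glue}
Let $\rho\colon Y\to V$ be a morphism of smooth separated three-dimensional schemes of finite type over a field, \'etale on a dense open $Y^\circ\subset Y$.
\begin{itemize}
\item[(i)] There is a smooth algebraic space $\cY$ of finite presentation which contains $V$ as an open subspace, and an \'etale map $Y\to\cY$ which agrees with $\rho$ on $Y^\circ$ and identifies $Y\setminus Y^\circ$ with $\cY\setminus V$. There is a retraction $\cY\to V$ inducing $\rho$.
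\item[(ii)] Let $f\colon C\to V$ be a map from a smooth curve. Suppose that at finitely many points the formal germ of $f$ is lifted to an arc on $Y$ with generic point in $Y^\circ$. Then there is a map $\tilde f\colon C\to\cY$ given by these arcs at these points, and by $f$ elsewhere.
\end{itemize}
\end{lm}
\begin{proof}
On $V\sqcup Y$, identify any two points of $V\sqcup Y^\circ$ with the same image in $V$. The diagonal is open and closed in $Y^\circ\times_VY^\circ$, so this is an \'etale equivalence relation. Let $\cY$ be the quotient. In (ii), the generic point of each arc is separable algebraic over the function field of the curve. So the arc is defined over the henselization, and hence over an \'etale neighbourhood. Now glue by \'etale descent.
\end{proof}

\begin{lm}\label{lm:def}
Let $\cY$ be a smooth three-dimensional algebraic space over an algebraically closed field, and $H=\sum H_i$ a simple normal crossing divisor on it. Let $C$ be a smooth projective curve, possibly disconnected. Let $f\colon C\to\cY$ be generically unramified on each component, with $f^{-1}(H)=\{p_1,\dots,p_r\}$. Put
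\[
\cN=\coker\Bigl(T_C\bigl(-\textstyle\sum p_j\bigr)\to f^*T_\cY(-\log H)\Bigr).
\]
The deformations of $(C,(p_j),f)$ in which each $f^*H_i$ remains the same combination of the $p_j$ are pro-represented by a ring $A$ with $\dim A\le h^0(\cN)$. If $H=\varnothing$, then $\dim A\ge\chi(\cN)$. Moreover,
\begin{equation}\label{eq:chi}
\chi(\cN)=\deg f^*T_\cY(-\log H)+r.
\end{equation}
\end{lm}
\begin{proof}
For $H=\varnothing$, the tangent space is $H^0(\cN)$ and the obstructions lie in $H^1(\cN)$; see \cite[\S3.4]{Ser06}. The \v Cech argument is \'etale local on the target, so it applies to algebraic spaces. In general, a local first-order change of $f$ preserves the divisors $f^*H_i$ exactly when it is a section of $f^*T_\cY(-\log H)$. The same argument therefore gives the tangent space $H^0(\cN)$. There are no infinitesimal automorphisms, because the map defining $\cN$ is injective. By Riemann--Roch, the source of this map has Euler characteristic $3\chi(\cO_C)-r$, and the target has Euler characteristic $\deg f^*T_\cY(-\log H)+3\chi(\cO_C)$.
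\end{proof}

\section{Curves with formal lifts form a scheme}\label{sec:D}

Keep the coordinates of Lemma \ref{lm:coord}, and fix positive integers $d,e,L$. Let $V$ be the total space of $\cO(L)^{\oplus2}$ over $\bP^1_R$. It contains $\bA^3_R$, with coordinate $t$ on the base and coordinates $z,w$ on the fibres.

Let $S$ be an $R$-algebra. Let $t\colon C\to\bP^1_S$ be finite locally free of degree $d$, and let $z,w$ be sections of $t^*\cO(L)$. Write the characteristic polynomial of $z+\epsilon w$, modulo $\epsilon^2$, as $P-\epsilon Q$ with $P,Q\in S[t][T]$. By Cayley--Hamilton,
\[
P(z)=0,\qquad Q(z)=P'(z)\,w.
\]
We call $(P,Q)$ the \emph{coefficients} of the curve. The polynomial $P$ is monic of degree $d$ in $T$, and $Q$ has degree less than $d$. In both, the coefficient of $T^{d-i}$ has degree at most $iL$ in $t$. All such pairs form an affine space $\cP$ over $R$.

For $(P,Q)\in\cP(S)$, put $\Lambda=S[t][T]/(P)$ and $\nu=\deg F+1$. Define
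\[
\Phi(U)=(P')^{\nu}\,F\bigl(t,T,Q/P',U/P'\bigr)\in\Lambda[U].
\]
Its derivative $\Phi'(U)=(P')^{\nu-1}(\partial F/\partial y)(t,T,Q/P',U/P')$ is divisible by $P'$. Let $\cD(S)$ be the set of quadruples $(P,Q,q,U)$, where $q\in S[t]$ is monic of degree $e$, the element $U$ lies in the $q$-adic completion $\widehat\Lambda$, and
\[
\Phi(U)=0,\qquad \Nm\Phi'(U)\in q\cdot\widehat{S[t]}^{\times}.
\]
One should think of $y=U/P'$ as a lift of the curve to the hypersurface, defined along $q=0$.

\begin{lm}\label{lm:D}
The functor $\cD$ is an affine scheme of finite type over $R$. It is quasi-finite over $\cP$.
\end{lm}
\begin{proof}
The first part follows Drinfeld \cite{Dri02}. Let $U_0\in\Lambda$ have degree less than $2e$ in $t$. Put $J=\Phi'(U_0)$, and let $J^\sharp\in\Lambda$ be its adjugate, so that $JJ^\sharp=\Nm J$. Consider the conditions
\begin{equation}\label{eq:Dr}
\Nm J=qu\ \text{ with $u$ invertible modulo $q$},\qquad J^\sharp\Phi(U_0)\equiv0\pmod{q^3}.
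\end{equation}
They define an affine scheme of finite type.

For $U=U_0+q^2v$ we have $\Nm\Phi'(U)\equiv\Nm J\pmod{q^2}$. So the first condition is equivalent to the norm condition in the definition of $\cD$. If it holds, then $J^\sharp$ is a non-zero-divisor in $\widehat\Lambda$, and
\[
J^\sharp\Phi(U)=J^\sharp\Phi(U_0)+q^3uv+q^4\Theta(v)
\]
for some polynomial $\Theta$. Thus $\Phi(U)=0$ implies the second condition. Conversely, under that condition Hensel's lemma gives a unique $v$ with $\Phi(U)=0$. Hence $\cD$ is the scheme defined by \eqref{eq:Dr}.

Now take a point of $\cD$ over an algebraically closed field $\Omega$. The polynomial $P$ is separable over $\Omega(t)$, since $P'$ divides $\Phi'(U)$. On each branch over a root of $q$, the function $y=U/P'$ is a simple root of $F$. For fixed $(P,Q)$, the simple roots of $F$ define a finite \'etale $\Omega(t)$-algebra in which $(P')^{\nu-1}b$ is invertible. Each root of $q$ lies under one of the finitely many zeros of this function. So there are finitely many $q$, and for each of them finitely many $U$.
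\end{proof}

Points of $\cD$ arise as follows. Let $S$ be complete local with algebraically closed residue field, and let $(C,t,z,w)$ be as above. Suppose that $y$ is a root of $F$ on the completion of $C$ along finitely many closed fibres of $t$ over $\bA^1$. Suppose also that $\Nm(P'(z)^{\nu-1}b)$ is nonzero modulo the maximal ideal of $S$ along each of these fibres, and vanishes at each of them. Let $q$ be the product of its Weierstrass polynomials. Define $U$ in the same way as $Q$, with $y$ in place of $w$. The discriminant of $P$ is a non-zero-divisor, so $\widehat\Lambda$ embeds in the completion of $\cO_C$, and $U$ maps to $P'(z)y$. Therefore $(P,Q,q,U)\in\cD(S)$, for $e=\deg q$.

\section{The main inequality}\label{sec:main}

Fix a family $(\cX,\Delta)$, a point $x$ and a section $\sigma$ through it. Fix also the following data over $K$:
\begin{itemize}
\item a morphism $\pi\colon Y\to X_K$, where $Y$ is a finite disjoint union of smooth varieties, each mapping birationally to $X_K$;
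\item an effective divisor $E$ on $Y$ with $\pi(E)=\{\sigma\}$;
\item an $\bR$-divisor $G\ge K_Y-\pi^*(K_{X_K}+\Delta_K)$ whose components with negative coefficient are contained in $E$.
\end{itemize}
We do not require $\pi$ to be proper. Choose coordinates as in Lemma \ref{lm:coord}, with $W$ so large that $G$ is supported over $W$ and each component of $Y$ maps by an open immersion over the complement of $W$.

\begin{Def}\label{def:test}
Let $R'$ be a trait over $R$, with uniformizer $\varpi'$, residue field $k'$ and fraction field $K'$. A \emph{surface germ} over $R'$ is a nonzero normal finite torsion-free $R'[\![t]\!]$-algebra $B$ with an $R[t]$-morphism $\varphi\colon\Spec B\to\cX$, such that:
\begin{itemize}
\item[(a)] all closed points map to $x$;
\item[(b)] $B/\varpi'$ is generically \'etale over $k'[\![t]\!]$, and $b$ is a non-zero-divisor in it.
\end{itemize}
The \emph{arcs} of $B$ are the normalized formal branches of the curve $\Spec(B\otimes_{R'}\overline{K'})$ at the zeros of $b$. A \emph{test surface} is a surface germ together with a lift of each of its arcs to $Y$, such that at least one lift meets $E$. Its \emph{size} and its \emph{cost} are
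\[
\mu=\sum_\gamma\ord_\gamma b,\qquad \kappa=\sum_\gamma\ord_\gamma G,
\]
where $\gamma$ runs through the lifted arcs.
\end{Def}

The ring $B$ is Cohen--Macaulay. If $h\in B$ divides a power of $b$, then $B/h$ is finite free over $R'$. Its rank is the sum of the orders of $h$ along the arcs of $B$, and also the sum of its orders along the branches of $B/\varpi'$. Consequently $\mu$ and
\[
\delta=\sum_\gamma\ord_\gamma D
\]
can be computed on the special fibre as well.

\begin{thm}\label{thm:main}
Suppose that $m=\mld_x(X_k,\Delta_k)\ge1$. Then every test surface has cost $\kappa\ge m-1$.
\end{thm}

\begin{proof}
We use induction on $\mu$, over all traits at once. After base change we may assume that the given test surface $B$ is defined over $R$. Let $d$ be its rank over $R[\![t]\!]$. In steps 1 and 2 we put $B$ into a large family. In steps 3 and 4 we study a general member of the special fibre of that family.

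\smallskip\noindent\emph{Step 1: algebraization.}
We may change $z$ and $w$ by elements of $b^NB$, for $N$ large. Indeed, Newton's lemma then gives a root of $F$ congruent to $y$ modulo $b^{N-1}$. Since $B$ is normal, this defines a new map to $\overline\cX$. Every function on $\overline\cX$ becomes a polynomial in $t,z,w,y$ after multiplication by $b$. So the new map is congruent to $\varphi$ modulo $b^{N-2}$. The arcs of $B$ are generically contained in $\{b\ne0\}$, where $\pi$ is a local isomorphism. For $N$ large the new arcs therefore lift to $Y$, with the same orders along $b$, $D$, $G$ and $E$.

The generators of the \'etale $k(\!(t)\!)$-algebra $(B/\varpi)[1/t]$ are dense. So we may first arrange that $z$ is one of them. Let $P$ be the characteristic polynomial of $z$, and put $\theta=\Nm(P'(z)b)\in R[\![t]\!]$. This is a non-unit which is nonzero modulo $\varpi$. By Weierstrass division, there is a monic $P^*\in R[t][T]$ congruent to $P$ modulo $\theta^{N+2}$. Newton's lemma gives a root $z^*\in B$ of $P^*$ with $z^*\equiv z\pmod{\theta^N}$. The characteristic polynomial of $z^*$ is still separable modulo $\varpi$, so it equals $P^*$.

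Let $\cC$ be the normalization of $\bP^1_R$ in $K(t)[T]/(P^*)$. By excellence, its completion along $\varpi=t=0$ is $B$. Hence $w$ is congruent modulo $\theta^N$ to a regular function $w^*$ on $t^{-1}(\bA^1_R)\subset\cC$. Replace $z,w,P$ by $z^*,w^*,P^*$.

Let $C$ be the normalization of $\cC_{\bar K}$, and put $g=d-\chi(\cO_C)$. Choose a resolution $Y_0\to X_k$ of the ideal $b\fm_x$, and let $H=\sum H_i$ be the reduced preimage of $\{b=0\}$. Choose an integer $c$ with
\begin{equation}\label{eq:c}
1+\ord_{H_i}\omega\le c\,\ord_{H_i}b\quad\text{for all }i.
\end{equation}
Finally, choose $L>c\mu+2g$ so large that $z$ and $w$ extend to sections of $t^*\cO(L)$ on $\cC$. The construction at the end of Section \ref{sec:D} gives a point $\xi=(P,Q,q,U)\in\cD(R)$.

\smallskip\noindent\emph{Step 2: a large family through $\xi$.}
Over $\bar K$ we have a map $f=(t,z,w)\colon C\to V$, with $\deg f^*T_V=d(2L+2)$. The arcs of $B$ are the germs of $C$ at those points over the roots of $q$ where $b$ vanishes. Apply Lemma \ref{lm:glue} with $Y^\circ=\{b\ne0\}$ to obtain $\tilde f\colon C\to\cY$. The ramification divisor of $Y\to V$ is $\dv_Y\omega$, and $\dv_Y\omega\le G+\pi^*D$. Lemma \ref{lm:def}, with empty boundary, shows that the universal deformation ring of $(C,\tilde f)$ has a quotient domain $A$ with
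\[
\dim A\ge d(2L+2)-\delta-\kappa.
\]

By Grothendieck's existence theorem we obtain a smooth curve $C_A$, finite over $\bP^1_A$, with sections $z,w$. At a point over a root of $q$, its completed local ring is $A[\![u]\!]$. If $b$ vanishes at this point, the \'etale map $Y\to\cY$ gives a deformation $\Spec A[\![u]\!]\to Y$ of the arc, and hence of $y$. At the remaining points $y$ deforms uniquely by Hensel's lemma. We obtain a map $\Spec A\to\cD$ which deforms $\xi_{\bar K}$.

We claim that $A$ is finite over the completed local ring of $\cP_{\bar K}$. If not, there is a nonconstant homomorphism $A\to\bar K[\![s]\!]$ along which $(P,Q)$ is constant. The resulting smooth curve is the normalization of a constant plane curve. So the curve and its map to $V$ are constant. The deformed arcs are then constant too, because $Y\to V$ is \'etale at their generic points. Thus the deformation is trivial, contradicting universality.

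Let $M\subset\cD$ be the Zariski closure of the image of $\Spec A$. It is integral and flat over $R$, it contains $\xi$, and
\begin{equation}\label{eq:lower}
\dim M_K\ge d(2L+2)-\delta-\kappa.
\end{equation}
The geometric generic point of $M$ has the following property.
\begin{itemize}
\item[$(*)$] The smooth projective model of $\{P=0\}$ has Euler characteristic $\chi(\cO_C)$, and $z$ and $w=Q/P'$ are sections of $t^*\cO(L)$ on it. Its germs at the zeros of $b$ over the roots of $q$ lift to $Y$. Their total orders along $b$, $D$, $G$ are $\mu$, $\delta$, $\kappa$, and at least one of them meets $E$.
\end{itemize}
Indeed, $(*)$ does not depend on the algebraically closed field over which it is tested. Over an algebraic closure of $\operatorname{Frac}A$ it follows from Weierstrass preparation in the rings $A[\![u]\!]$.

\smallskip\noindent\emph{Step 3: specialization.}
The special fibre of $M$ is nonempty, since $M$ contains $\xi$. Let $Z$ be any of its components. Then
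\begin{equation}\label{eq:dim}
\dim Z=\dim M_K.
\end{equation}
Choose a trait $R'$ dominating the one-dimensional local ring $\cO_{M,Z}$, with residue field $k'=\overline{k(Z)}$. From now on $(P,Q,q,U)$ denotes the resulting point of $\cD(R')$.

Let $\cC'$ be the normalization of $\bP^1_{R'}$ in $K'(t)[T]/(P)$. After a finite extension of $R'$, its generic fibre is smooth. Since $P$ is separable modulo $\varpi'$, the special fibre is generically \'etale over $\bP^1$. It is reduced, because $\cC'$ is normal. By $(*)$, the sections $z$ and $w=Q/P'$ of $t^*\cO(L)$ are regular on the generic fibre. They are also regular at the generic points of the special fibre, and hence on all of $\cC'$.

The completion of $\cC'$ along $q=0$ is a product of complete normal local domains $B_\fn$. Each contains the root $y=U/P'$ of the monic polynomial $F$. The element $b$ divides $q$, so it is a non-zero-divisor modulo $\varpi'$. We obtain maps $\Spec B_\fn\to\overline\cX$. Let $B'$ be the product of those $B_\fn$ whose closed point maps to $x$.

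Each arc in $(*)$ belongs to one of the $B_\fn$. An arc which meets $E$ is centred at $\sigma$, so it belongs to a factor of $B'$. Thus $B'$ is a test surface. The discarded arcs miss $E$, so they have non-negative order along $G$. Therefore the size and the cost of $B'$ satisfy $\mu'\le\mu$ and $\kappa'\le\kappa$. If $\mu'<\mu$, we are done by induction. We may thus assume that no arc was discarded.

\smallskip\noindent\emph{Step 4: the dimension of $Z$.}
Let $C_0$ be the normalization of $\cC'_{k'}$, with its map $f_0\colon C_0\to V$. It has at most $d$ components, and
\[
\chi(\cO_{C_0})\ge\chi(\cO_{\cC'_{k'}})=\chi(\cO_C).
\]
So every component has genus at most $g$.

Let $p_1,\dots,p_r\in C_0$ be the points corresponding to the branches of $B'/\varpi'$. These branches lift to arcs $\gamma_1,\dots,\gamma_r$ on $Y_0$, centred over $x$. By step 3 and the discussion after Definition \ref{def:test},
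\[
\sum_j\ord_{\gamma_j}b=\mu,\qquad\sum_j\ord_{\gamma_j}D=\delta.
\]
Lemma \ref{lm:mld}(iii) gives
\[
\alpha_j:=\sum_i a(H_i)\ord_{\gamma_j}H_i\ge m.
\]

Apply Lemma \ref{lm:glue} over $k$ to $Y_0\to V_k$, with $Y_0^\circ=Y_0\setminus H$. We obtain a space $\cY_0$ containing the divisor $H$. Over $k'$ we obtain a map $\tilde f_0\colon C_0\to\cY_0$ with $\tilde f_0^{-1}(H)=\{p_1,\dots,p_r\}$. The inclusion $\tilde f_0^*T_{\cY_0}(-\log H)\subset f_0^*T_V$ is an isomorphism away from the $p_j$. By \eqref{eq:a}, its colength at $p_j$ is
\[
l_j=\sum_i(1+\ord_{H_i}\omega)\ord_{\gamma_j}H_i=\alpha_j+\ord_{\gamma_j}D.
\]
Let $\cN_0$ be the sheaf attached to $\tilde f_0$ in Lemma \ref{lm:def}. By \eqref{eq:chi},
\[
\chi(\cN_0)=d(2L+2)-\delta-\sum_j(\alpha_j-1).
\]

We claim that $H^1(\cN_0)=0$. The vector fields along the fibres of $V\to\bP^1$ give a map
\[
t^*\cO(L)^{\oplus2}\bigl(-\textstyle\sum l_jp_j\bigr)\longrightarrow\cN_0.
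\]
Its cokernel is torsion, because $t$ is separable on $C_0$. By \eqref{eq:c} we have $\sum l_j\le c\mu$. So on each component the source is a sum of line bundles of degree at least $L-c\mu>2g$. It has no $H^1$, and the claim follows.

Spread out $(C_0,(p_j),\tilde f_0)$ to a family over a smooth $k$-variety $Z'$ which is quasi-finite and dominant over $Z$. After shrinking $Z'$, the contact orders with the $H_i$ are constant, and $h^0=\chi(\cN_0)$ in every fibre. The coefficients of this family are given by the composite $Z'\to Z\to\cP$, which is quasi-finite by Lemma \ref{lm:D}. At a closed point of $Z'$, this map factors formally through the deformation space of Lemma \ref{lm:def}. Hence the completed local ring of $Z'$ is finite over the deformation ring, and
\begin{equation}\label{eq:upper}
\dim Z\le d(2L+2)-\delta-\sum_j(\alpha_j-1).
\end{equation}

Combining \eqref{eq:lower}, \eqref{eq:dim} and \eqref{eq:upper}, we obtain
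\[
\kappa\ge\sum_{j=1}^r(\alpha_j-1)\ge r(m-1)\ge m-1.\qedhere
\]
\end{proof}

\begin{rem}
The hypothesis $m\ge1$ is needed because we do not control the number $r$ of branches. Apart from resolution, the dimension enters through \eqref{eq:chi}. In dimension $n$ that formula has an extra term $(n-3)\chi(\cO_C)$. For $n>3$, a drop in genus between steps 2 and 4 would weaken the inequality. Some restriction is to be expected, since semicontinuity of minimal log discrepancies in families fails in higher dimensions, even in characteristic zero \cite{NS26}.
\end{rem}

\section{Semicontinuity and deformation}

We now construct test surfaces as complete intersections. Keep a family, a section $\sigma$ through $x$, and coordinates. Let $I$ be the ideal of $\sigma$, and choose finitely many elements of $I$ which generate $\cO(\cX)$ as an $R$-algebra. Given $\ell\in I$ and $N\ge1$, consider the sums of $\ell$ and an $R$-linear combination of the monomials of degrees $N$ and $N+1$ in these generators. We call such a sum a \emph{general element of $\ell+I^N$} if its coefficients avoid a prescribed proper closed subset over $K$, and their reductions avoid one over $k$. Both conditions can be met, since each residue class of coefficients is Zariski dense over $K$.

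\begin{lm}\label{lm:ci}
Let $W_1\subset X_K$ be a closed subset of dimension at most one which contains the singular locus. Let $h_1$ be general in $\ell_1+I^{N_1}$. Then, for any $\ell_2$ and $N_2$, let $h_2$ be general in $\ell_2+I^{N_2}$.
\begin{itemize}
\item[(i)] The surface $\{h_1=0\}\subset X_K$ is smooth outside a finite set, and it meets $W_1$ in a finite set.
\item[(ii)] The curve $\{h_1=h_2=0\}\subset X_K$ is generically smooth, and it meets $W_1$ at most in $\sigma$.
\item[(iii)] The normalization $B$ of the reduction of $\widehat\cO_{\cX,x}/(h_1,h_2)$ is a surface germ. Its arcs centred at $\sigma$ are the branches at $\sigma$ of the curve in (ii).
\end{itemize}
\end{lm}
\begin{proof}
Away from $\sigma$, the chosen monomials span the first-order jets at every point of either fibre. The usual count of incidence conditions gives (i) and (ii). It also shows that $\{h_1=h_2=0\}\subset X_k$ is a curve on which $b$, $t$ and $dt\wedge dh_1\wedge dh_2$ have finitely many zeros. So $\widehat\cO_{\cX,x}/(h_1,h_2)$ is finite over $R[\![t]\!]$, and it is \'etale at the generic points of its special fibre. All its components have dimension at least two by Krull's theorem, so they dominate $\Spec R[\![t]\!]$. This gives (iii).
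\end{proof}

The next two propositions treat divisors over the generic fibre whose centre is a curve or a point. In both, $(\cX,\Delta)$ is a family and $x\in X_k$ is a closed point with $m=\mld_x(X_k,\Delta_k)\ge1$. We abbreviate $X=X_{\bar K}$.

\begin{prop}\label{prop:curve}
Let $\Gamma\subset X$ be an irreducible curve with generic point $\eta$. If some point of $\Gamma$ specializes to $x$, then $m\le\mld_\eta(X,\Delta_{\bar K})+1$.
\end{prop}
\begin{proof}
The local ring at $x$ of the closure of $\Gamma$ has dimension two, so it has infinitely many primes of height one. Hence infinitely many points of $\Gamma$ specialize to $x$. We may therefore take $\sigma$ to be such a point in any given dense open subset of $\Gamma$.

We first construct two smooth varieties $Y_1,Y_2$, birational over $X$. The first will be proper over a neighbourhood of $\sigma$, with effective crepant boundary $\Delta_1$. The second will contain a prime divisor $E$ over $\sigma$.

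Suppose that $\mld_\eta\le1$, and let $E_1$ be any divisor with centre $\Gamma$ and $a(E_1)\le1$. On the minimal resolution of the surface $\Spec\cO_{X,\eta}$, the crepant boundary is effective. As long as the centre of $E_1$ is a closed point, blow it up. By \eqref{eq:surface} the boundary has multiplicity at least one there, so it remains effective. After finitely many steps $E_1$ appears. Spread out the result to $Y_1$ over a neighbourhood of $\eta$, and choose $\sigma$ in this neighbourhood. Let $\Psi\subset E_1$ be an irreducible curve over $\sigma$. Blowing up its generic point gives $Y_2$ and $E$, with
\[
a(E)=2-\mult_\Psi\Delta_1\le a(E_1)+1.
\]

Suppose instead that $\mld_\eta>1$. Then $X$ is smooth at $\eta$, and $\mld_\eta=2-\mult_\eta\Delta$ by \eqref{eq:surface}. Let $Y_1$ be the smooth locus, choose $\sigma\in Y_1$, and let $Y_2$ be the blowup of $Y_1$ at $\sigma$. Its exceptional divisor satisfies
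\[
a(E)=3-\mult_\sigma\Delta\le\mld_\eta+1.
\]

In both cases it suffices to prove that $m\le a(E)$. Shrink $Y_2$ around the generic point of $E$, so that the crepant boundary on it is $(1-a(E))E$. Put
\[
Y=Y_1\sqcup Y_2\sqcup X_{\mathrm{sm}},\qquad G=(a(E)-1)E.
\]
These are data as in Section \ref{sec:main}. Choose coordinates accordingly.

Take an irreducible curve in $Y_2$, not contained in $\{b=0\}$, with a smooth branch $\gamma$ transversal to $E$. Choose $\ell_1,\ell_2\in I$ which vanish on its image in $X$ and generate the ideal of this image at its generic point. Apply Lemma \ref{lm:ci} with $N_1=N_2=N$ large and with $W_1$ the singular locus. The functions $h_1,h_2$ have order at least $N$ along $\gamma$. In local coordinates on $Y_2$, some $2\times2$ minor of their Jacobian matrix has order along $\gamma$ bounded independently of $N$. By Newton's lemma, $h_1$ and $h_2$ vanish on an arc $\gamma'$ which agrees with $\gamma$ to high order. This arc is transversal to $E$, and its image is an arc of $B$.

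Lift this arc by $\gamma'$. Lift the other arcs centred at $\sigma$ to $Y_1$, using properness. Lift the remaining arcs to $X_{\mathrm{sm}}$, using Lemma \ref{lm:ci}(ii). The resulting test surface has cost $a(E)-1$, and Theorem \ref{thm:main} gives $m\le a(E)$.
\end{proof}

\begin{prop}\label{prop:point}
Let $E_0$ be a divisor over $X$ whose centre is a closed point $\sigma$ specializing to $x$. Then $a(E_0)\ge1$.
\end{prop}
\begin{proof}
Suppose that $a(E_0)<1$. Choose a log resolution $\pi\colon Y\to X$ which contains $E_0$ and on which the ideal of $\sigma$ becomes invertible. Put $E=\pi^{-1}(\sigma)$. Obtain $G$ from $K_Y-\pi^*(K_X+\Delta_{\bar K})$ by deleting the components with negative coefficient which are not contained in $E$. Then $G$ is exceptional, and its coefficient along $E_0$ is negative. Let $W_1$ be the image of the exceptional locus, and choose coordinates as in Section \ref{sec:main}.

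Pick a point of $E_0$ which lies on no other exceptional divisor. Pick a nonzero $\ell_1\in I$ such that the strict transform of $\{\ell_1=0\}$ passes through this point. If $N_1>\ord_{E_0}\ell_1$, the same holds for a general $h_1\in\ell_1+I^{N_1}$.

Let $\Sigma$ be the localization at $\sigma$ of the reduced surface $\{h_1=0\}$. By Lemma \ref{lm:ci}(i), it is regular and disjoint from $W_1$ away from $\sigma$. Choose a resolution $\widetilde\Sigma\to\Sigma$ which maps to $Y$, and let $\Gamma_1,\dots,\Gamma_n$ be the curves over $\sigma$. The pullback $G_\Sigma$ of $G$ is supported on the $\Gamma_i$. It has a negative coefficient, because the strict transform of $\Sigma$ meets $E_0$ in a curve through the chosen point.

The intersection matrix of the $\Gamma_i$ is negative definite. So we can find a $\bQ$-divisor $\Xi$ supported on them for which the numbers $-\Xi\cdot\Gamma_i$ are any prescribed positive rationals. Then $-\Xi$ is relatively ample, and all coefficients of $\Xi$ are positive. Choose these numbers so that
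\[
-\Xi\cdot G_\Sigma<0.
\]
Replace $\Xi$ by a large multiple. Then it is integral and $\cO(-\Xi)$ is globally generated. Its sections lie in the maximal ideal of $\cO_{\Sigma,\sigma}$, since this ring has finite colength in its normalization.

A general section has order exactly $\ord_{\Gamma_i}\Xi$ along each $\Gamma_i$. After multiplication by a unit, it lifts to some $\ell_2\in I$. For $N_2$ large, a general $h_2\in\ell_2+I^{N_2}$ has the same orders. Thus $\dv h_2=\Xi+\widetilde C$ on $\widetilde\Sigma$, where $\widetilde C$ is the strict transform of the curve in Lemma \ref{lm:ci}(ii).

Lift all arcs of the resulting surface germ to $Y$. Those not centred at $\sigma$ miss $W_1$, so they contribute nothing to the cost. Therefore
\[
\kappa=\widetilde C\cdot G_\Sigma=-\Xi\cdot G_\Sigma<0.
\]
This contradicts Theorem \ref{thm:main}.
\end{proof}

We can now prove the two theorems of the introduction.

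\begin{thm}\label{thm:lsc}
Let $(X,\Delta)$ be a three-dimensional pair over an algebraically closed field $k$. Then $x\mapsto\mld_x(X,\Delta)$ is lower semicontinuous on closed points, and $\mld_x(X,\Delta)\le3$.
\end{thm}
\begin{proof}
Let $\lambda\in\bR$. By Lemma \ref{lm:mld}(i), the set $\{x:\mld_x\le\lambda\}$ is constructible. To show that it is closed, take an irreducible curve $\Gamma$ whose general point lies in it, and a point $x\in\Gamma$. We must show that $\mld_x\le\lambda$. We may assume that the pair is log canonical at $x$. Then $\mld_\eta\ge0$ at the generic point $\eta$ of $\Gamma$, and Lemma \ref{lm:mld}(ii) gives $1\le\mld_\eta+1\le\lambda$.

If $\mld_x<1$, there is nothing to prove. Otherwise apply Proposition \ref{prop:curve} to the constant family over $k[\![s]\!]$ and the curve $\Gamma_{\bar K}$. It gives $\mld_x\le\mld_\eta+1\le\lambda$.

The upper bound follows, since a general point has minimal log discrepancy $3$.
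\end{proof}

\begin{thm}\label{thm:def}
Let $(\cX,\Delta)$ be a family over a trait whose special fibre is canonical (resp.\ terminal). Let $E$ be an exceptional divisor over $X_{\bar K}$ whose centre contains a point specializing to $X_k$. Then $a(E)\ge1$ (resp.\ $a(E)>1$). In particular, if $\cX$ is proper, then $(X_{\bar K},\Delta_{\bar K})$ is canonical (resp.\ terminal).
\end{thm}
\begin{proof}
Suppose that the centre is a curve. Its closure meets $X_k$ in a set of pure dimension one. At a general point $x$ of this set, Lemma \ref{lm:mld}(ii) gives $\mld_x\ge2$ (resp.\ $\mld_x>2$). Now Proposition \ref{prop:curve} gives $a(E)\ge\mld_x-1$, as required.

Suppose that the centre is a point $\sigma$ specializing to $x$. The canonical case is Proposition \ref{prop:point}. In the terminal case the special fibre is klt, and $\mld_x>1$. Choose a function $h$ near $x$ which vanishes on $\sigma$ but not on $X_k$. For small $\epsilon>0$, the special fibre of $(\cX,\Delta+\epsilon\dv h)$ still has minimal log discrepancy at least one at $x$. Proposition \ref{prop:point}, applied to this family, gives $a(E)\ge1+\epsilon\ord_Eh>1$.
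\end{proof}

\end{document}
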